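\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\bC{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\bN{\mathbb{N}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\mA{\mathcal{A}}
\def\mC{\mathcal{C}}
\def\mE{\mathcal{E}}
\def\mR{\mathcal{R}}
\def\mT{\mathcal{T}}
\def\mZ{\mathcal{Z}}
\def\del{\partial}
\def\co{\colon\thinspace}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\wgt}{wgt}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Spectral gaps and category]{Gaps between Lagrangian spectral invariants and the Lusternik--Schnirelmann category}
\author{Claude}
\date{Autonomous unpublished manuscript}
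\subjclass[2020]{Primary 53D12, 53D40; Secondary 55M30}
\keywords{Spectral invariants, Lagrangian intersections, category weight, Arnold conjecture.}

\begin{abstract}
Let $L$ be a closed Lagrangian submanifold such that the symplectic and Maslov classes vanish on $\pi_2(M,L)$. We strengthen Leclercq's estimate for the difference of two higher order spectral invariants of $L$. We also show that a cohomology class of category weight $k$ forces a chain of $k$ Floer strips between two spectral invariants, which multiplies the gap by $k$. We then prove that the weight cannot be replaced by the Lusternik--Schnirelmann category: there are closed simply connected manifolds $L$ of arbitrarily large category such that the zero section of $T^*L$ meets one of its Hamiltonian images in exactly four points. This disproves the degenerate Arnold conjecture for weakly exact Lagrangians, both in cotangent bundles and in closed symplectic manifolds.
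\end{abstract}

\maketitle

\section{Introduction}

Leclercq \cite{Le} attached spectral invariants to a weakly exact Lagrangian $L$ and a Hamiltonian image $L'$ of it. Using the spectral sequence of Barraud and Cornea \cite{BC1,BC2}, he also defined invariants of higher order, and he proved that a non trivial differential keeps two of them apart by a definite amount. The homological invariants have since been extended to monotone Lagrangians \cite{LZ} and compared with relative Gromov widths \cite{KS}. Spectral invariants with chain level local coefficients appear, in the Hamiltonian setting, in \cite{BDHO}.

The purpose of such a gap theorem is to do Lusternik--Schnirelmann theory with the action functional. We first sharpen the theorem and make the gap grow with the category weight. We then show that the statement one would most like to reach in this direction, the degenerate Arnold conjecture, is false by an arbitrarily large margin.\\

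Throughout, $(M,\omega)$ is closed or convex at infinity and $L$ is a closed connected Lagrangian of dimension $n$. We assume that $\omega$ and the Maslov class $\mu$ vanish on $\pi_2(M,L)$. Coefficients are in $\bZ_2$ unless otherwise stated. Let $H$ be a compactly supported Hamiltonian and $L'=(\phi_H^1)^{-1}(L)$. When $L$ and $L'$ are transverse, let $r(L,L')$ be the supremum of the radii of families of disjoint symplectic balls, one centered at each point of $L\cap L'$, in which $L$ and $L'$ read as $\bR^n$ and $i\bR^n$. We put
\[
\rho(L,L'):=\frac{\pi r(L,L')^2}{2}.
\]

Fix a map from $L$ to a simply connected space $X$, and let $E_X(L)$ be the Serre spectral sequence of the pull-back of the path fibration of $X$. A non zero element $\alpha$ of its $r$--th page, $r\geq 2$, has two spectral invariants $\underline{c}^r(\alpha)\leq\overline{c}^r(\alpha)$, recalled in \S\ref{sec:higher}. If $d^r\alpha=\beta\neq 0$, the main theorem of \cite{Le} (Theorem 1.5 there) gives $\underline{c}^r(\alpha)-\underline{c}^r(\beta)\geq 0$ and $\overline{c}^r(\alpha)-\underline{c}^r(\beta)\geq\rho(L,L')$. In fact, each of the two invariants drops by the full amount.

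\begin{theo}\label{theo:gap}
Let $L'$ be transverse to $L$. If $d^r\alpha=\beta\neq 0$ in $E_X(L)$, then
\[
\underline{c}^r(\alpha)-\underline{c}^r(\beta)\geq\rho(L,L')
\quad\text{and}\quad
\overline{c}^r(\alpha)-\overline{c}^r(\beta)\geq\rho(L,L').
\]
\end{theo}

This estimate accounts for a single Floer strip. To produce several, we use the category weight \cite{FH,Ru1}. Recall that a map $f$ has $\cat f\leq j$ if its domain is covered by $j+1$ open sets on each of which $f$ is null-homotopic, and that $\cat L$ is the category of the identity.

\begin{defi}
The \emph{weight} $\wgt(u)$ of a non zero class $u\in H^*(L)$ of positive degree is the largest $k$ such that $f^*u=0$ for every map $f$ from a compact polyhedron to $L$ with $\cat f<k$. We denote by $e(L)$ the weight of the generator of $H^n(L)$.
\end{defi}

Weights lie between $1$ and $\cat L$, and they are superadditive under cup product. Hence $e(L)$, which is the mod $2$ Toomer invariant, is at least the number of factors in a longest non zero product of classes of positive degree. It can be larger: $e(L)=n$ for every aspherical $L$, whatever its cohomology ring. See \cite{CLOT,Ru1} for these facts.

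Let $\sigma(\alpha;H)$ be the spectral number of a non zero class $\alpha\in H_*(L)$, and $c(\alpha;L,L')=\sigma(\alpha;H)-\sigma(1;H)$ its normalized version, $1$ being the class of a point. The next result requires neither transversality nor any condition on $\pi_1(L)$.

\begin{theo}\label{theo:chain}
Assume that $L\cap L'$ is finite. Let $u\in H^*(L)$ have positive degree and weight $k$, and let $\alpha\in H_*(L)$ satisfy $u\cap\alpha\neq 0$. For every admissible $J$ there are chords $x_0,\dots,x_k$ of $H$, each joined to the next by a non constant Floer strip, such that
\[
\sigma(\alpha;H)\geq\mA_H(x_0)>\dots>\mA_H(x_k)\geq\sigma(u\cap\alpha;H).
\]
\end{theo}

\begin{coro}\label{coro:weight}
If $L'$ is transverse to $L$, and $u$, $\alpha$ are as above, then
\[
c(\alpha;L,L')-c(u\cap\alpha;L,L')\geq\wgt(u)\,\rho(L,L').
\]
In particular Hofer's distance satisfies $\nabla(L,L')\geq c([L];L,L')\geq e(L)\,\rho(L,L')$, and there are examples in every dimension where both are equalities. Without transversality, $\#(L\cap L')\geq e(L)+1$.
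\end{coro}

This improves \cite[Corollaries 1.7 and 1.8]{Le}. Chains whose length is the cup-length go back to Hofer \cite{Ho} and Floer \cite{Fl}; see \cite{AAC} for chains controlled by the spectral norm. The last assertion of the corollary is close to Rudyak's work \cite{Ru2} and could be obtained by his method. What Theorem \ref{theo:chain} adds is a chain of length $\wgt(u)$ located between two given spectral numbers.\\

One would like a chain of $\cat L$ strips, as for the gradient flow of a function. The corresponding form of the Arnold conjecture states that
\begin{equation}\label{eq:arnold}
\#(L\cap L')\geq\Crit(L)\quad\text{whenever }\ \omega|_{\pi_2(M,L)}=0,
\end{equation}
where $\Crit(L)\geq\cat L+1$ is the least number of critical points of a smooth function on $L$; see \cite[Conjecture 1.3]{HP}, \cite[Conjecture 1.1]{Bl} and \cite[Conjecture 1.1]{BB}. It holds for the diagonal of a closed symplectically aspherical manifold \cite{RO,Ru2}. Hirschi and Porcelli \cite{HP} proved cup-length bounds in generalized cohomology theories. For the zero section of $T^*L$, the lower bounds of Laudenbach and Sikorav \cite{LS} and of Moyaux and Vandembroucq \cite{MV} are stable versions of $\Crit(L)$ and $\cat L+1$. Degenerate Arnold conjectures were recently disproved in the presence of spheres of non zero area \cite{Ji,OA,Go,BK,JY}, but those examples say nothing about (\ref{eq:arnold}). Our main result is the following.

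\begin{theo}\label{theo:main}
For every $k$ there is a closed simply connected manifold $L$ with $\cat L\geq k$, and a compactly supported Hamiltonian diffeomorphism $\phi$ of $T^*L$, such that
\[
\#\big(L\cap\phi(L)\big)=4 .
\]
The same holds with $T^*L$ replaced by a suitable closed K\"ahler manifold $M$, in which $L$ is Lagrangian and $\omega$ and $\mu$ vanish on $\pi_2(M,L)$.
\end{theo}

Thus (\ref{eq:arnold}) fails, and no unbounded function of $\cat L$ bounds the number of intersection points from below. In these examples there is no chain of more than three strips, so the weight cannot be replaced by the category in Theorem \ref{theo:chain}.

The proof has three ingredients. The first is a finite complex of large category which stably behaves like a suspension. Iwase \cite{Iw} showed that stabilization can lower the category by one; we obtain an unbounded drop from McGibbon's extension \cite{Mc} of Miller's theorem \cite{Mi}. The second is the passage from cone attachments to degenerate critical points, an idea of Takens \cite{Ta} and Cornea \cite{Co}. It gives a function with two critical points once auxiliary variables are added. The third is a linear shear which turns some of the coordinates of $L$ itself into these auxiliary variables, while keeping the Lagrangian embedded. This last step is related to the perturbation of clean intersections \cite{Po} used in \cite{OA,BK}.\\

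\noindent{\bf Organization of the paper.} Section \ref{sec:recalls} collects the Floer theory that we use. Theorems \ref{theo:gap} and \ref{theo:chain} and Corollary \ref{coro:weight} are proved in Section \ref{sec:gaps}. Section \ref{sec:main}, which is independent of the previous two, contains the proof of Theorem \ref{theo:main}. In Section \ref{sec:final} we state what remains open.

\section{Recalls and notation}\label{sec:recalls}

Statements and sections of \cite{Le} are numbered as in its arXiv version.

\subsection{Strips and compactness}\label{sec:strips}

We work in the component of the constant paths in the space of paths from $L$ to $L$. The action $\mA_H$ is single valued there. Its critical points are the \emph{chords} of $H$. A chord is determined by its initial point, which lies in $L\cap L'$. An \emph{admissible} $J$ is a time-dependent compatible almost complex structure, adapted to the convex end if there is one. A \emph{strip} is a finite energy solution $v\co\bR\times[0,1]\to M$ of
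\[
\del_sv+J_t(\del_tv-X_H^t(v))=0,\qquad v(\bR\times\{0,1\})\subset L,
\]
in our component. We do not divide by translations, and we call $v$ constant if it does not depend on $s$. A \emph{chain} is a sequence of non constant strips, each beginning at the chord where the previous one ends.

There is no bubbling, so the following standard facts hold (see \cite{Ho,Fl}).
\begin{itemize}
\item[(C1)] If $(H_i,J_i)\to(H,J)$ smoothly, the data being fixed outside a compact set, then every sequence of $(H_i,J_i)$--strips of bounded energy has a subsequence converging in $C^\infty_{\rm loc}$ to an $(H,J)$--strip.
\item[(C2)] Assume that $H$ has finitely many chords. Every strip $v$ converges to chords $v(\pm\infty)$, and its energy is $\mA_H(v(-\infty))-\mA_H(v(+\infty))$. Let $v_i\to v$ in $C^\infty_{\rm loc}$, with $v_i(+\infty)=y$ for all $i$. If $v(+\infty)\neq y$, there is a chain from $v(+\infty)$ to $y$. If $v(+\infty)=y$, the convergence is uniform on $[0,\infty)\times[0,1]$.
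\end{itemize}

\begin{lemm}\label{lemm:area}
Let $L'$ be transverse to $L$ and $\hbar<\rho(L,L')$. There is a regular admissible $J$ for which every non constant strip has energy at least $\hbar$.
\end{lemm}

\begin{proof}
This is the area estimate of \cite[\S4.4]{Le}, which follows \cite{BC1}. The substitution $v\mapsto(\phi_H^t)^{-1}v$ turns strips into holomorphic strips with boundary on $L$ and $L'$, of the same energy. Choose balls as in the definition of $r(L,L')$, of a radius $\varepsilon$ with $\pi\varepsilon^2/2>\hbar$. Take an almost complex structure which, after this substitution, is standard on the balls. A non constant strip has two distinct ends. Reflection in $\bR^n$ and $i\bR^n$ and the monotonicity inequality show that it has area at least $\pi\varepsilon^2/4$ in each of the two corresponding balls. By (C1), the bound $\hbar$ then holds for all nearby structures, among which there are regular ones.
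\end{proof}

\subsection{Homological spectral invariants}\label{sec:homological}

For a regular pair $(H,J)$, the number $\sigma(\alpha;H)$ is the least $\nu$ such that the image of $\alpha$ under the PSS isomorphism is represented by a Floer cycle made of chords of action at most $\nu$. It is independent of $J$ and continuous in $H$ for the uniform norm, so it extends to all $H$ \cite[\S3.3]{Le}. Moreover $c([L];L,L')\leq\nabla(L,L')$ \cite[Proposition 1.3]{Le}.

Let $P_0$ be a generic cycle in $L$, Poincar\'e dual to $u$. Counting rigid strips with $v(0,0)\in P_0$ defines an endomorphism of the Floer complex. Under the PSS isomorphism it induces $\alpha\mapsto u\cap\alpha$ \cite[\S\S3.1--3.2]{Le}.

\subsection{Spectral invariants of higher order}\label{sec:higher}

Let $\mR$ be the algebra of cubical chains on the Moore loop space of $X$. The extended Floer complex of \cite{BC1} is $\mC=\mR\otimes CF_*(L,L;H,J)$. Its differential is $d=d_0+\del$, where $d_0$ is the differential of $\mR$, and $\del(a\otimes x)$ only involves chords of smaller index which are joined to $x$ by a chain of strips.

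Let $F_p$ be the submodule spanned by the chords of index at most $p$. The pages of the associated spectral sequence are
\[
E^r_p=Z^r_p\big/\big(Z^{r-1}_{p-1}+dZ^{r-1}_{p+r-1}\big),\qquad Z^r_p=\{z\in F_p\mid dz\in F_{p-r}\}.
\]
For $r\geq2$, the extended PSS morphism identifies them with those of $E_X(L)$ \cite{BC2}. Let $\mC^\nu$ be the subcomplex spanned by the chords of action at most $\nu$. Then
\begin{align*}
\overline{c}^r(\alpha)&=\inf\{\nu\mid\alpha\text{ comes from }E^r(\mC^\nu)\}-\sigma(1;H),\\
\underline{c}^r(\alpha)&=\inf\{\nu\mid\alpha\text{ maps to zero in }E^r(\mC/\mC^\nu)\}-\sigma(1;H).
\end{align*}
These numbers do not depend on $J$ \cite[\S4.2]{Le}.

\section{Distinguishing spectral invariants}\label{sec:gaps}

\subsection{Proof of Theorem \ref{theo:gap}}

Fix $0<\hbar<\rho(L,L')$ and choose $J$ by Lemma \ref{lemm:area}. Then $\del\mC^\nu\subset\mC^{\nu-\hbar}$ for all $\nu$. On the other hand, $d_0$ preserves the summand $\mR\otimes x$ of each chord $x$. Let $\alpha\in E^r_p$.

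Suppose that $\alpha$ is represented by $z\in Z^r_p\cap\mC^\nu$. Since $F_{p-r}\subset Z^{r-1}_{p-1}$, we may delete from $z$ all terms of index at most $p-r$. Then $d_0z$ only has terms of index greater than $p-r$, while $dz\in F_{p-r}$. Hence $dz$ is the part of $\del z$ of index at most $p-r$, and it lies in $\mC^{\nu-\hbar}$. This cycle represents $\beta$. Therefore $\overline{c}^r(\beta)\leq\overline{c}^r(\alpha)-\hbar$.

Suppose now that $\alpha$ maps to zero in $E^r(\mC/\mC^\nu)$, and let $z\in Z^r_p$ represent it. We can write $z=y+dw+t$ with $y\in F_{p-1}$ and $t\in\mC^\nu$. Split $t=t'+t''$, where $t''\in F_{p-1}$ and $t'$ only has terms of index at least $p$. As $dt=dz+dy$ lies in $F_{p-1}$, the element $d_0t'$ is the part of $\del t$ of index at least $p$. Thus $dt'=d_0t'+\del t'$ lies in $\mC^{\nu-\hbar}$, and
\[
dz\equiv d(y+t'')\pmod{\mC^{\nu-\hbar}}.
\]
In the quotient $\mC/\mC^{\nu-\hbar}$, the element $y+t''$ therefore belongs to $Z^{r-1}_{p-1}$, and $\beta=[dz]$ vanishes on the $r$--th page. So $\underline{c}^r(\beta)\leq\underline{c}^r(\alpha)-\hbar$. We conclude by letting $\hbar$ tend to $\rho(L,L')$. \qed

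\subsection{Proof of Theorem \ref{theo:chain}}

Let $\mZ$ be the set of strips, constant ones included, whose two ends have action in $[\sigma(u\cap\alpha;H),\sigma(\alpha;H)]$. It is compact by (C1). The \emph{depth} of a chord is the maximal length of a chain of strips of $\mZ$ starting from it. We assume that all depths are less than $k$ and derive a contradiction.\\

\noindent{\it (Step 1)} Choose a dense sequence $s_1=0,s_2,\dots$ in $\bR$, and define
\[
\ev\co\mZ\to L^{\bN},\qquad\ev(v)=(v(s_i,0))_i .
\]
The point $\ev(v)$ determines the curve $v(\cdot,0)$, hence the chord $v(+\infty)$. For $0\leq j<k$, let $S_j$ be the image of the set of strips such that $v(+\infty)$ has depth $j$. These sets partition $\ev(\mZ)$. By (C2), each union $\bigcup_{i\geq j}S_i$ is compact, so each $S_j$ is locally closed.

We claim that the first projection $\pr_1$ is null-homotopic on $S_j$. Consider
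\[
S_j\times[0,\infty]\to L,\qquad(\ev(v),s)\mapsto v(s,0).
\]
To check continuity, take a sequence $\ev(v_i)$ which converges in $S_j$. After extraction, $v_i\to v$ in $\mZ$ and $v_i(+\infty)=y$ is constant. The chords $v(+\infty)$ and $y$ have the same depth, so no chain joins them. By (C2) they coincide and the convergence is uniform on $[0,\infty)\times[0,1]$. This proves continuity. At $s=\infty$ the map takes finitely many values, and $L$ is connected. The claim follows.

As $L$ is an absolute neighborhood retract, $\pr_1$ is null-homotopic on an open neighborhood $O_j$ of $S_j$ in $L^{\bN}$.\\

\noindent{\it (Step 2)} Let $\ev_N$ consist of the first $N$ components of $\ev$. By compactness there are $N$ and a compact polyhedral neighborhood $U$ of $\ev_N(\mZ)$ in $L^N$ such that $\bigcup_jO_j$ contains all sequences whose first $N$ terms form a point of $U$. Fixing the remaining terms, we see that $\pr_1\co U\to L$ has category less than $k$. Hence $\pr_1^*u$ vanishes on $U$. By duality, the class $\pr_1^*u\in H^*(L^N)$ is Poincar\'e dual to a smooth singular cycle $P$ whose support misses $U$.\\

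\noindent{\it (Step 3)} Choose regular pairs $(H_i,J_i)$ converging to $(H,J)$, and small generic perturbations $P_i$ of $P$ which still miss $U$. Count the rigid $(H_i,J_i)$--strips with $\ev_N(v)\in P_i$. The marked points are at fixed distances from each other, so they stay on one component when a strip breaks. The count is therefore a chain map, and homologous cycles give chain homotopic maps. Since $P_i$ is homologous to $P_0\times L^{N-1}$, this map induces the cap product with $u$ (\S\ref{sec:homological}).

Apply it to a cycle which represents $\alpha$ and has action at most $\sigma(\alpha;H_i)$. The result represents $u\cap\alpha$, so it contains a chord of action at least $\sigma(u\cap\alpha;H_i)$. We obtain a strip $v_i$ with $\ev_N(v_i)\notin U$, along which the action stays in $[\sigma(u\cap\alpha;H_i),\sigma(\alpha;H_i)]$. A subsequence converges to some $v\in\mZ$. But $\ev_N(v)$ lies in the interior of $U$, a contradiction. \qed

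\subsection{Proof of Corollary \ref{coro:weight}}

Apply Theorem \ref{theo:chain} with the structure given by Lemma \ref{lemm:area}. Each of the $\wgt(u)$ strips lowers the action by at least $\hbar$, which gives the first inequality as $\hbar\to\rho(L,L')$. Taking $\alpha=[L]$ and $u$ the top class gives the bounds involving $e(L)$.

For the equality case, let $f\co S^1\to[0,A]$ be a surjective Morse function with two critical points. The zero section and the graph of $df$ bound two bigons of area $A$ in $T^*S^1$. At each intersection point, two of the four sectors lie in the bigons and the other two lie in regions of infinite area. Moser's argument thus gives two disjoint discs, of any area less than $2A$, centered at these points and meeting the two curves along their axes.

Now let $L=T^n$ and let $L'$ be the graph of the differential of $\sum_if(q_i)$. The products of these discs show that $\rho(L,L')\geq A$. Clearly $\nabla(L,L')\leq nA$, and $e(T^n)=n$. So all the inequalities are equalities. \qed

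\begin{rema}
In \cite[\S5.3]{Le}, the cup-length ${\rm cl}(L)$ is one more than the number of factors. With that convention, the example of $T^2$ shows that the multiplier in \cite[Corollary 1.8]{Le} should read ${\rm cl}(L)-1$.
\end{rema}

\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

In this section homology has integer coefficients unless otherwise stated.

\subsection{A complex of large category which is stably a suspension}

We use the following theorem of McGibbon \cite{Mc}: \emph{if $\Phi$ is a connected infinite loop space with torsion fundamental group and $S$ is a finite nilpotent complex, then the space of based maps from $\Phi$ to the profinite completion of $S$ is weakly contractible.} For simply connected $S$ the profinite completion is the product of the $p$--completions, so the same holds for each of them.

\begin{prop}\label{prop:Y}
For every $k\geq1$ there are a finite simply connected complex $Y$ with $\cat Y\geq k$, a finite connected complex $Z$, an integer $N\geq2$, and maps
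\[
\pi\co\Sigma Z\to Y,\qquad s\co\Sigma^NY\to\Sigma^{N+1}Z
\]
such that $\Sigma^N\pi\circ s$ is homotopic to the identity.
\end{prop}

\begin{proof}
Let $G=S^3$ act on the quaternions $\bH$ by multiplication. Let $V$ be the associated quaternionic line bundle over $BG=\bH P^\infty$; its pull-backs are also denoted by $V$. The action on the one-point compactification $S^{\bH}$ fixes $0$ and the base point $\infty$. Let $\Phi_N$ be the $G$--space of paths from $0$ to $\infty$ in $\Omega^N\Sigma^NS^{\bH}$, and put
\[
\Phi=\bigcup_N\Phi_N,\qquad\mE=EG\times_G\Phi\longrightarrow BG .
\]
Forgetting the action, $\Phi$ is weakly equivalent to the $2$--connected infinite loop space $\Omega^\infty\Sigma^\infty S^3$. The definition is made so that the following holds:
\begin{itemize}
\item[$(*)$] Over a finite complex mapping to $\mE$, the fiberwise inclusion $S^0=\{0,\infty\}\to S^V$ becomes null-homotopic, as a fiberwise based map, after finitely many suspensions.
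\end{itemize}

\noindent{\it (Step 1: the homology of $\mE$.)} Sending a unit quaternion to the ray through it defines a $G$--map $S^3\to\Phi$. This is the stabilization map, hence a rational equivalence. Since $EG\times_GS^3$ is contractible, $\mE$ is rationally acyclic. It is also simply connected, with finitely generated homotopy groups. So it has a CW model $E$ with finite skeleta $E^d$, and the reduced homology groups of $E$ are finite.\\

\noindent{\it (Step 2: the sphere bundle $S(V^{\oplus k})$ has no section over $E$.)} Let $\mT\to BG$ be the fiberwise $2$--completion \cite{BoK} of $S(V^{\oplus k})\to BG$. Its fiber $\widehat S$ is the $2$--completion of $S^{4k-1}$. A section over $E$ would give a map from $E$ to $\mT$ over $BG$. Up to homotopy, such a map is a section of the fiberwise mapping space, a fibration over $BG$ with fiber ${\rm Map}(\Phi,\widehat S)$.

By McGibbon's theorem, the inclusion of the constant maps $\widehat S\to{\rm Map}(\Phi,\widehat S)$ is a weak equivalence. Hence $\mT\to BG$ would have a section (this argument is Zabrodsky's lemma). Then $H^*(\bH P^\infty;\bZ_2)$ would inject into $H^*(\mT;\bZ_2)$. This is impossible, because $\mT$ has the mod $2$ cohomology of $EG\times_GS^{4k-1}\simeq\bH P^{k-1}$.\\

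\noindent{\it (Step 3: there is no section over $E^d$ for $d$ large.)} Let $\Gamma_d$ be the set of homotopy classes of sections over $E^d$ which extend to $E^{d+1}$. The successive obstructions to a homotopy between two such sections lie in the groups $H^j(E;\pi_j(S^{4k-1}))$, $j\leq d$. These are finite by Step 1, so $\Gamma_d$ is finite. If every $\Gamma_d$ were non empty, their inverse limit would be non empty. The homotopy extension property would then give a section over $E$, contradicting Step 2.\\

\noindent{\it (Step 4: the complex $Y$.)} Fix such a $d\geq1$, and let $Y=D(V)/S(V)$ be the Thom space of $V$ over $E^d$. It is a finite $3$--connected complex. The pull-back of $V$ to $D(V)$ is trivialized over $S(V)$ by the tautological section. It therefore descends to a bundle $V_Y$ over $Y$, whose restriction to the zero section $E^d$ is $V$.

If $\cat Y<k$, then $Y$ is covered by $k$ open sets over which $V_Y$ is trivial. A partition of unity gives a nowhere vanishing section of $V_Y^{\oplus k}$, which contradicts Step 3. Thus $\cat Y\geq k$.

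Finally, over $E^d$, smash the fiberwise cofiber sequence $S(V)_+\to S^0\to S^V$ with $S^V$ and collapse the base. As $V$ is trivial over $S(V)$, we obtain a cofiber sequence
\[
\Sigma^4S(V)_+\stackrel{\pi}{\longrightarrow}Y\longrightarrow{\rm Th}(V\oplus V).
\]
The second map is stably null by $(*)$, so $\pi$ has a stable section. All the complexes are finite, hence this section exists after finitely many suspensions. Take $Z=\Sigma^3S(V)_+$.
\end{proof}

\subsection{From a cone to a critical point}

The local model in the next lemma is that of Takens \cite{Ta}; see also \cite{Co}. We give the proof since we need control along the boundary.

Let $C$ be a compact $m$--manifold with corners and $F_0\co C\to[1,4]$ a smooth function. We assume that $\del C=V_-\cup V_+\cup\del_vC$, where $V_-=F_0^{-1}(1)$ and $V_+=F_0^{-1}(4)$ are regular levels, and that $F_0$ restricts to a submersion $\del_vC\to[1,4]$. We write ${\rm Cone}(A)$ for the cone on a space $A$.

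\begin{lemm}\label{lemm:cone}
Assume that $C$, $V_-$ and $V_+$ are simply connected. Let $A$ be a finite connected complex with $m\geq4\dim A+6$, and let $\varphi\co({\rm Cone}(A),A)\to(C,V_-)$ induce an isomorphism in relative homology. Then there is a smooth function on $C$ which equals $F_0$ near $\del C$ and has exactly one critical point.
\end{lemm}

\begin{proof}
{\it (Step 1: embedding the cone.)} Choose a small closed ball $D$ in the interior of $C$, with center $p$ and polar coordinates $(\theta,t)\in S^{m-1}\times[0,1]$. Choose a collar $V_-\times[2,3]$ disjoint from $D$. We call its last coordinate $t$ as well, and arrange that $t$ is a decreasing function of $F_0$, with $t=3$ on $V_-$.

Realize $A$ as a polyhedron in $\bR^q\subset S^{m-1}$, where $q=2\dim A+1$. Let $A'$ be a compact smooth regular neighborhood of $A$ in $\bR^q$. We view $\varphi$ as a map on $A'\times[0,3]$ which collapses $A'\times\{0\}$. Since $m\geq2(q+1)+1$, general position allows us to homotope it, as a map of pairs, to an embedding of the cone such that:
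\begin{itemize}
\item it is the radial cone over $A'$ in $D$, for $t\leq1$;
\item it lies in the interior of $C$, outside $D$ and the collar, for $1<t<2$;
\item it is vertical in the collar and avoids $\del_vC$, for $t\geq2$.
\end{itemize}
The tubular neighborhood theorem thickens it to an embedding of $T'\times(0,3]$ with the same three properties, where $T'$ is an open neighborhood of $A$ in $S^{m-1}$. In this way $T'$ is also an open subset of $V_-$.

Let $T\subset T'$ be a compact smooth regular neighborhood of $A$ in $S^{m-1}$. Choose $h\co S^{m-1}\to[-1,1]$ such that $0$ is a regular value, $T=\{h\leq0\}$, and $h=1$ outside a compact subset of $T'$. Extending $h|_{T'}$ by $1$, we also regard $h$ as a function on $V_-$.\\

\noindent{\it (Step 2: a function near the cone.)} Choose smooth functions $\chi$ and $\tau$ on $[0,3]$ such that $\chi=1$ and $\tau=0$ on $[0,2]$, $\chi=0$ near $3$, and $\tau'>|\chi'|$ on $(2,3]$. On the open set
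\[
O={\rm int}\,D\;\cup\;\big(T'\times(0,3]\big)\;\cup\;\big(V_-\times(2,3]\big)
\]
put
\[
G=e^{-1/t}\,\eta,\qquad\eta=\chi(t)h-\tau(t),
\]
and $G(p)=0$. This function is smooth, and flat at $p$. Note that $\del_t\eta=0$ for $t\leq2$ and $\del_t\eta<0$ for $t>2$.

The set $P=\{G\leq0\}$ is compact. It is the union of the cone on $T$ and of the part of the collar where $\eta\leq0$. On $P\setminus\{p\}$ we have
\[
\del_tG=e^{-1/t}(t^{-2}\eta+\del_t\eta)<0,
\]
except at the points where $t\leq2$ and $h=0$. At those points $dh\neq0$. So $p$ is the only critical point of $G$ in some compact neighborhood $O'\subset O$ of $P$.

For small $\delta>0$, the set $C_\delta=\{G\leq\delta\}\cap O'$ is thus a compact cobordism from $V_-$ to the regular level $\Sigma=\{G=\delta\}\cap O'$. Near $C_\delta\cap\del C$, the function $G$ depends only on $F_0$, with positive derivative. The gradient flow identifies $C_\delta\setminus P$ with $\Sigma\times(0,\delta]$.

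The sets $C_\delta$ form a basis of neighborhoods of the polyhedron $P$, and the inclusions between them are homotopy equivalences. So $P\to C_\delta$ is a homotopy equivalence. Moreover $P$ retracts by deformation onto $K=V_-\cup\varphi({\rm Cone}(A))$. The hypothesis on $\varphi$ now gives $H_*(C,C_\delta)=0$. Also, $C_\delta\simeq K$ is simply connected.\\

\noindent{\it (Step 3: the complement is a product.)} Let $C'$ be the closure of $C\setminus C_\delta$. By excision, $H_*(C',\Sigma)=0$. We claim that $\Sigma\simeq C_\delta\setminus P$ and $C'\simeq C\setminus P$ are simply connected.

A loop in $C_\delta\setminus P$ bounds a disc in $C_\delta$. The embedded cone on $A$ has codimension at least $3$, so we may assume that the disc misses $K$. We then push it out of $P$: first from $(T\setminus A)\times(0,3]$ to $\del T\times(0,3]$, next along the collar to $\{G=0\}\setminus\{p\}$, and finally along the gradient of $G$. The same argument applies to paths, and to $C$ in place of $C_\delta$. The claim follows.

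Hence $C'$ is a simply connected $h$--cobordism from $\Sigma$ to $V_+$, of dimension at least $6$, trivialized along $\del_vC$ by $F_0$. By the relative $h$--cobordism theorem \cite{Sm}, the trivialization extends to $C'$. Using uniqueness of collars, we can therefore extend $G|_{C_\delta}$ to $C$ without new critical points, so that near $\del C$ it equals $\beta\circ F_0$ for some $\beta\co[1,4]\to\bR$ with $\beta'>0$. The range of this extension is $\beta([1,4])$, and $\beta^{-1}\circ G$ is the required function.
\end{proof}

\subsection{A stabilized function with two critical points}

\begin{prop}\label{prop:F}
For every $k$ there are an open subset $\Omega\subset\bR^w$, a proper Morse function $g\co\Omega\to[0,\infty)$ with finitely many critical points, an integer $a$, and a smooth function $F\co\Omega\times\bR^a\to\bR$ such that:
\begin{itemize}
\item[(1)] $\Omega$ is the interior of a regular neighborhood of a simply connected polyhedron $Y$ of codimension at least $3$, with $\cat Y\geq k$;
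\item[(2)] $F(x,y)=g(x)-|y|^2$ outside a compact set;
\item[(3)] $F$ has exactly two critical points.
\end{itemize}
\end{prop}

\begin{proof}
Take $Y$, $Z$, $N$, $\pi$ and $s$ from Proposition \ref{prop:Y}. Put $a=N+1$ and $A=\Sigma^{a-1}Y$, and choose $w\geq4\dim A+6$. Embed a polyhedral model of $Y$ in $\bR^w$, and let $\Omega$ be as in (1).

Choose $g$ with a minimum $x_0$ at level $0$ and all its other critical values in $[2,3]$. Put
\[
W=\{g\leq4\},\qquad B=\{g\leq1\},\qquad W_0=\{1\leq g\leq4\}.
\]
Then $B$ is a ball and $W\simeq Y$. By general position, $W_0$ and $\del W$ are simply connected. Let $F_0=g(x)-|y|^2$ and
\[
C=\{1\leq F_0\leq4,\ |y|^2\leq3\}.
\]
On $\del_vC=C\cap\{|y|^2=3\}$ we have $g\geq4$, so $F_0$ restricts to a submersion there. All the critical points of $F_0$ except $(x_0,0)$ lie in the interior of $C$. It is therefore enough to check the hypotheses of Lemma \ref{lemm:cone}.

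First, $V_+\cong\del W\times D^a$ is simply connected. Next, $C$ retracts by deformation onto its part over $W_0$, by flowing $x$ down to the level $g=4$ when $g(x)>4$. Thus $(x,y)\mapsto(x,\sqrt{g(x)-1}\,y)$ is a homotopy equivalence of pairs
\[
(W_0,\del B)\times(D^a,S^{a-1})\longrightarrow(C,V_-).
\]
Here $(X_1,A_1)\times(X_2,A_2)$ stands for $(X_1\times X_2,\,A_1\times X_2\cup X_1\times A_2)$. In particular $C$ and $V_-$ are simply connected.

The pair $({\rm Cone}(Z),Z)\times(D^a,S^{a-1})$ consists of a contractible space and a subspace equivalent to $\Sigma^aZ$. So $s\co A\to\Sigma^aZ$ extends to a map from $({\rm Cone}(A),A)$ to this pair. View $\pi$ as a map $({\rm Cone}(Z),Z)\to(W,x_0)$, and compose:
\[
({\rm Cone}(A),A)\longrightarrow({\rm Cone}(Z),Z)\times(D^a,S^{a-1})\stackrel{\pi\times{\rm id}}{\longrightarrow}(W,B)\times(D^a,S^{a-1}).
\]
Up to suspension isomorphisms, this map induces $(\Sigma^N\pi\circ s)_*$ in homology, which is an isomorphism. Since $\dim A+1<w$, we can perturb it to miss $\{x_0\}\times D^a$, and then push it into $(W_0,\del B)\times(D^a,S^{a-1})$. By excision it still induces an isomorphism. This is the required map $\varphi$.
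\end{proof}

\subsection{Absorbing the auxiliary variables}

The function $F$ has $a$ negative directions at infinity, so it cannot be glued near the minimum of a function on a closed manifold. For Lagrangian intersections, however, the sign of these directions can be changed. We write $\Gamma_f$ for the graph of $df$, and we put $q(x,y)=g(x)+|y|^2$.

\begin{lemm}\label{lemm:shear}
There is a compactly supported Hamiltonian diffeomorphism $\kappa$ of $T^*(\Omega\times\bR^a)$ such that $\kappa(\Gamma_q)$ meets the zero section in exactly two points.
\end{lemm}

\begin{proof}
Let $(\xi,\zeta)$ be the coordinates dual to $(x,y)$. The shear
\[
\psi(x,y;\xi,\zeta)=(x,y+\zeta;\xi,\zeta)
\]
is a symplectomorphism of $T^*(\Omega\times\bR^a)$ which fixes the zero section pointwise. It sends $(x,y;dg,-2y)$ to $(x,-y;dg,-2y)$. Hence $\psi(\Gamma_{F_0})=\Gamma_q$, where $F_0=g-|y|^2$.

The graphs of the functions $F_0+t(F-F_0)$, $0\leq t\leq1$, coincide outside a compact set. Pull $F-F_0$ back to the cotangent bundle, and cut it off away from the compact set swept out by the moving parts of these graphs. Its Hamiltonian flow gives a compactly supported Hamiltonian diffeomorphism $\kappa_0$ with $\kappa_0(\Gamma_{F_0})=\Gamma_F$.

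Put $\kappa=\psi\kappa_0\psi^{-1}$. Then $\kappa(\Gamma_q)=\psi(\Gamma_F)$, and this Lagrangian meets the zero section exactly at the critical points of $F$.
\end{proof}

\subsection{End of the proof of Theorem \ref{theo:main}}

\subsubsection{The cotangent bundle}

The function $q$ is proper. Choose $R>4$ so large that $\Omega_R=\{q<R-1\}$ contains all the critical points of $q$, and that the isotopy defining $\kappa$ is supported in $T^*\Omega_R$. Define
\[
L=\{(x,y,z)\in\Omega\times\bR^a\times\bR\mid q(x,y)+z^2=R\}.
\]
This closed hypersurface of $\bR^{w+a+1}$ bounds a regular neighborhood of $Y$, so it is simply connected. The projection $L\to\Omega$ has a section over the deformation retract $\{g\leq4\}$ of $\Omega$. Hence $L$ dominates $Y$, and $\cat L\geq k$.

Choose $\vartheta\co\bR\to\bR$ smooth, with $\vartheta'>0$ and $\vartheta(z)=z|z|$ for $|z|\geq1$. Let $f=\vartheta(z)$ on $L$. The disjoint open sets $L_-=\{z<-1\}$ and $L_+=\{z>1\}$ are both identified with $\Omega_R$ by the coordinates $(x,y)$. In these coordinates,
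\[
f=q-R\ \text{ on }L_-,\qquad f=R-q\ \text{ on }L_+ ,
\]
and $f$ has no critical point outside $L_-\cup L_+$.

Let $\kappa_-$ be $\kappa$, acting on $T^*L_-$. Let $\kappa_+$ be the conjugate of $\kappa$ by fiberwise multiplication by $-1$, acting on $T^*L_+$. Both extend by the identity to compactly supported Hamiltonian diffeomorphisms of $T^*L$. The graph $\Gamma_f$ is itself the image of the zero section under such a diffeomorphism. Hence
\[
L'=\kappa_-\kappa_+(\Gamma_f)
\]
equals $\phi(L)$ for some compactly supported Hamiltonian diffeomorphism $\phi$.

By Lemma \ref{lemm:shear}, $L'$ meets the zero section twice over $L_-$ and twice over $L_+$. Over the rest of $L$ it coincides with $\Gamma_f$, which does not meet the zero section there. This proves the first assertion.

\subsubsection{A closed ambient manifold}

Conjugating $\phi$ by a fiberwise dilation, we can make its isotopy supported in any given neighborhood of the zero section. By Weinstein's neighborhood theorem, it remains only to embed $L$ as a Lagrangian in a closed K\"ahler manifold $M$ with $\omega$ and $\mu$ vanishing on $\pi_2(M,L)$.

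Let $n=\dim L$ and $\mathbb{T}=\bC/(\bZ+i\bZ)$. The Weierstrass function $\wp$ commutes with complex conjugation, and it maps the real interval $(0,1/2)$ diffeomorphically onto a half-line $I$. Translate the hypersurface $L$ into $I^{n+1}$. Approximate a defining function of $L$ in the $C^1$ sense by a real polynomial $Q$, of degree at most $d$ in each variable. One component of the real zero set of $Q$ is then diffeomorphic to $L$.

The polynomials of this multidegree in $\wp(z_1),\dots,\wp(z_{n+1})$ form a linear system without base points on $\mathbb{T}^{n+1}$. Its real members are Zariski dense. By Bertini's theorem, after a small real perturbation of $Q$, the divisor defined by $Q(\wp(z_1),\dots,\wp(z_{n+1}))$ is smooth. Let $M$ be its component containing our copy of $L$, with the restriction of the flat K\"ahler form.

Complex conjugation is antisymplectic and fixes $L$ pointwise, so $L$ is Lagrangian. The class $[\omega]$ is the restriction of a class on $\mathbb{T}^{n+1}$, and so is $c_1(M)$ by the adjunction formula. Both therefore vanish on $\pi_2(M)$. Since $L$ is simply connected, $\pi_2(M)\to\pi_2(M,L)$ is onto. Thus $\omega$ and $\mu$ vanish on $\pi_2(M,L)$. \qed

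\section{Final remarks}\label{sec:final}

\begin{rema}
The number four in Theorem \ref{theo:main} is optimal up to one. Indeed, by Corollary \ref{coro:weight} and Poincar\'e duality, at least three intersection points are needed unless $L$ is a mod $2$ homology sphere. Our manifolds are not, since they dominate $Y$ and $H^4(Y;\bZ_2)\neq0$. We do not know whether three points can be achieved with $\cat L$ arbitrarily large.
\end{rema}

\begin{rema}
Two of the four intersection points are degenerate, and our construction gives no control on $r(L,L')$ after a perturbation. Thus Theorem \ref{theo:main} does not decide whether $c([L];L,L')\geq\cat(L)\,\rho(L,L')$ for all transverse pairs. By Corollary \ref{coro:weight}, this inequality holds whenever $e(L)=\cat L$, for instance when $L$ is aspherical.
\end{rema}

\end{document}
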